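\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\rr}{\mathsf r}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Im}{\operatorname{Im}}
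\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}\ }

\title[Breakup of invariant circles]
{On hyperbolicity of renormalization and the breakup of invariant circles for area-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The breakup of invariant circles of area-preserving twist maps is believed to be governed by a hyperbolic fixed point of renormalization. The existing rigorous results on this fixed point concern the golden mean and are computer-assisted.

We give an analytic proof of the renormalization picture for rotation numbers whose partial quotients lie between $N$ and $2N$, with $N$ large. For each of them the standard map has an analytic invariant circle below a critical parameter, a circle with singular invariant measure at that parameter, and no circle above it. For a constant partial quotient $a$, the threshold is approached at a universal rate $\delta_a\sim\pi\sqrt a$.
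\end{abstract}

\maketitle

\section{Introduction}

An area-preserving map can lose its regular dynamics in two classical ways: an elliptic orbit goes through a cascade of period doublings, or an invariant circle breaks up. The model for the second transition is the standard map
\begin{equation}\label{std}
(x,w)\mapsto(x+w+k\sin x,\ w+k\sin x).
\end{equation}
For Diophantine $\omega$ and small $k$, KAM theory provides an analytic invariant circle with rotation number $\omega$. For $k>4/3$ there is no essential invariant circle \cite{Ma}. Greene \cite{Gr}, and Shenker and Kadanoff \cite{SK}, found numerically that the circle disappears at a sharp threshold $k_c(\omega)$, and that self-similar scaling sets in there.

MacKay \cite{McK} explained these observations by renormalization; an approximate scheme had been proposed by Escande and Doveil \cite{ED}. In his picture, the renormalization operator has a \emph{critical} fixed point with a single unstable direction. Its stable manifold separates the maps which have a smooth circle from those which have none, and the standard family crosses this manifold transversally.

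Parts of this picture have been proved for the golden mean. Koch constructed a critical fixed point and critical tori for Hamiltonian flows \cite{K1,K2}. Arioli and Koch constructed the fixed point of MacKay's operator \cite{AK}. Koch \cite{K3} proved hyperbolicity of an extension of its third iterate, leaving open whether the unstable direction consists of commuting pairs. All these proofs are computer-assisted. They do not identify the stable manifold with the boundary of existence of the circle, and they do not place the standard map on it. As far as we know, there is no irrational $\omega$ for which the parameters $k\ge0$ admitting a circle are known to form an interval.

The situation for period doubling is similar. Its fixed point was found with a computer by Eckmann, Koch and Wittwer \cite{EKW}, and the results on rigidity \cite{GJM} and geometry \cite{GL} of its Cantor set rest on computer-assisted bounds. Gaidashev and Lilja \cite{GL} point out that an analytic proof of hyperbolicity of renormalization is missing in the area-preserving setting.

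In this paper we give such a proof for the breakup of circles, and derive the rest of MacKay's picture from it. We consider the uncountable set of rotation numbers
\[
\Omega_N=\{[a_1,a_2,\dots]:\ N\le a_n\le 2N\},\qquad
[a_1,a_2,\dots]=\frac1{a_1+[a_2,a_3,\dots]},
\]
where $N$ is any sufficiently large integer.

\bigskip
\noindent{\bf Hyperbolicity of Renormalization.} {\it For rotation numbers in $\Omega_N$, renormalization of reversible twist maps has a uniformly hyperbolic critical set with one unstable direction. For $\omega=[a,a,\dots]$ it has a critical fixed point, with unstable eigenvalue $\delta_a=(\pi+o(1))\sqrt a$.}

\bigskip
\noindent{\bf Sharp Breakup.} {\it For $\omega\in\Omega_N$, the standard map has an invariant circle with rotation number $\omega$ if and only if $k\le k_c(\omega)$. The circle is analytic for $k<k_c(\omega)$, and
\begin{equation}\label{kc}
k_c(\omega)=\frac{\pi^2}{a_1}-\frac{\pi}{a_1^{3/2}}
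\left(\ln\frac{\Theta\,a_1^{3/2}a_2}{8\pi^4}+o(1)\right),\qquad N\to\infty,
\end{equation}
where $\Theta=1118.82\dots$ is Lazutkin's constant. The same transition takes place in an open set of reversible families.}

\bigskip
These are Theorems A and B below. We then describe the maps at the threshold.

\bigskip
\noindent{\bf Universality and geometry at the threshold.}

\noindent{\it $(1)$ (Theorem C.) For $\omega=[a,a,\dots]$, Greene's residues converge at the threshold to a universal positive number. Greene's approximations to the threshold converge like $\delta_a^{-n}$.}

\noindent{\it $(2)$ (Theorem D.) The invariant measure on the critical circle has Hausdorff dimension $O(\ln N/\sqrt N)$. In particular it is singular, and the circle is not $C^2$.}

\bigskip
The proofs exploit the fact that a critical circle with small rotation number is exponentially close to the separatrices of a fixed point. The return map near the circle is then exponentially close to an explicit separatrix map. Near a resonance, this map is again almost a standard map, with parameter
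\[
k'\approx\frac{\pi\Theta}{8}\,k^{-3/2}\exp\bigl(a\sqrt k-\pi^2/\sqrt k\bigr).
\]
Hyperbolicity comes from this formula, once it is proved uniformly on a complex ball in a space of maps.

The separatrix map and its local approximation by the standard map are due to Chirikov \cite{Ch}. They were used rigorously by Treschev \cite{Tr} to find the width of stochastic layers; see also \cite{TZ}, and \cite{BeG} for numerical work on $k_c$ near resonances. Our charts along the separatrices follow Fontich and Sim\'o \cite{FS}. Estimating the splitting through a linear difference equation near the complex singularities goes back to Lazutkin \cite{La}; see \cite{Ge,MSS}. We prove only an upper bound of this kind, and obtain the asymptotics from Gelfreich's theorem and the Schwarz lemma. As in cylinder renormalization \cite{Ya}, we glue MacKay's commuting pair into a single map. The use of large partial quotients as a small parameter is familiar from the work of Inou and Shishikura \cite{IS}.

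Our method does not give an explicit $N$, and it says nothing about the golden mean or about period doubling.

\section{Preliminaries}

\subsection{Twist maps}
For $(x,y)\in\C^2$ write $m=(x+y)/2$ and $v=y-x$. For $0<\eps\le1/2$ let
\[
U_\eps=\{(x,y):\ |\Im m|<2\ln(1/\eps),\ |v|<10\}.
\]
A \emph{generating function} is a holomorphic function $L$ on some $U_\eps$ which is even and $2\pi$-periodic in $m$. It defines a map $f(x,p)=(y,p')$ by
\[
p=-\partial_1L(x,y),\qquad p'=\partial_2L(x,y).
\]
This map is exact symplectic and commutes with the translation by $(2\pi,0)$, which we write as $z\mapsto z+2\pi$. It is \emph{reversible}: $\rr f\rr=f^{-1}$, where $\rr$ changes the sign of the first coordinate. It has fixed points on the lines $x=0$ and $x=\pi$.

The function
\[
L_k=\tfrac12v^2+\tfrac k2(2-\cos x-\cos y)
\]
generates the standard map, with $w=p-\frac k2\sin x$. We denote by $f_{k,P}$ the map generated by $L_k+P$, where
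\[
P(0,0)=P(\pi,\pi)=0,\qquad
\|P\|_\eps=\sup_{U_\eps}\frac{|P|}{(|v|+\eps e^{|\Im m|/2})^3}<\infty .
\]
Every bounded generating function on $U_\eps$ has exactly one such decomposition, up to an additive constant. We also need the \emph{separatrix maps}, generated by
\[
W_{k,\chi}=\Bigl(\frac{2\pi}{\chi}\Bigr)^2
\Bigl(e^{-\chi v/2\pi}-1+\frac{\chi v}{2\pi}\Bigr)+\frac k2(2-\cos x-\cos y),
\qquad W_{k,0}=L_k .
\]
Such a map is the composition of the half-kick $p\mapsto p+\frac k2\sin x$, the drift $x\mapsto x-\frac{2\pi}{\chi}\ln(1-\frac{\chi p}{2\pi})$, and the half-kick again.

For $0<\omega<1$, an \emph{$\omega$-circle} of a real map is an essential simple closed invariant curve in the annulus $0<v<2\pi$, along which $x$ advances on average by $2\pi\omega$ per iterate. It is a \emph{KAM circle} if it is analytic and the dynamics on it is analytically conjugate to a rotation.

By Birkhoff's theorem, an essential invariant curve of a twist map is a Lipschitz graph. The Lipschitz constant depends only on the twist and on $C^1$ bounds, and the orbits on the curve are action minimizing \cite{He,MF}. In particular, the existence of an $\omega$-circle is a closed condition, and a curve with rotation number in $(0,1)$ automatically has $0<v<2\pi$.

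\subsection{Results used in the sequel}

\begin{theorem}[Moser \cite{Mo,SM}]\label{moser}
Let $g_0$ be a holomorphic symplectic map near a hyperbolic fixed point with positive multipliers. On a fixed neighborhood of this point, every holomorphic symplectic map $g$ close to $g_0$ is the time-one map of a Hamiltonian $\HH_g$. This Hamiltonian is a function of $\xi_1\xi_2$, where $(\xi_1,\xi_2)$ are holomorphic symplectic coordinates centered at the fixed point of $g$. The coordinates and $\HH_g$ depend holomorphically on $g$.
\end{theorem}

The uniformity in $g$ comes from the proof by majorants; compare \cite{FS}. Every holomorphic first integral of $g$ is a function of $\xi_1\xi_2$. Hence $\HH_g$ is unique among Hamiltonians close to $\HH_{g_0}$ which vanish at the fixed point.

\begin{theorem}[Lazutkin \cite{La}, Gelfreich \cite{Ge}]\label{gelf}
As $k\to0^+$, the separatrices of \eqref{std} meet at their first intersection with the line $x=\pi$ at an angle $(\pi\Theta+o(1))k^{-1}e^{-\pi^2/\sqrt k}$, where $\Theta>0$.
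\end{theorem}

For the non-vanishing of $\Theta$ see also \cite{Su}. We never use its value.

\begin{theorem}[Averaging \cite{Ne,BG}]\label{aver}
Let $f=\id+\sigma X_H+O(\sigma^2)$ be a real-analytic exact symplectic map of the cylinder, with uniform bounds on a fixed complex domain. For small $\sigma$, on a smaller domain, $f$ is $O(e^{-c/\sigma})$-close to the time-$\sigma$ map of a real-analytic Hamiltonian $\tilde H=H+O(\sigma)$ on the cylinder.
\end{theorem}

\begin{theorem}[Invariant curve theorem \cite{Ru,SM}]\label{kam}
There is $C_1$ with the following property. Let $0<\varrho<1/2$ and $\operatorname{dist}(j\omega,\Z)\ge\varrho/j$ for all $j\ge1$. Let $F$ be a real-analytic map of an annulus in $\R/\Z\times\R$ with the intersection property. If $F$ is $\varrho^{C_1}$-close to $(\theta,I)\mapsto(\theta+\omega+I,I)$ on $|\Im\theta|,|I|<\varrho$, then $F$ has a KAM circle with rotation number $\omega$.
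\end{theorem}

We also use Ushiki's theorem \cite{Us}: an entire diffeomorphism of the plane has no connection between saddles.

Throughout, $c$ and $C$ are positive constants independent of $\eps$ and $N$, and $o(1)$ is uniform as $\eps\to0$ or $N\to\infty$.

\subsection{Circles far below the threshold}

\begin{lemma}\label{sub}
There are $c_0\in(0,1)$ and $C_2$, with $C_2\sqrt{2c_0}\le1/2$, such that the following holds for large $N$. Let $W_{k,\chi}+Q$ be a real generating function with
\[
0\le k\le 2c_0/N,\qquad|\chi|\le1,\qquad
\sup_{U_{1/2}}|Q|\le N^{-C_2}e^{-C_2N\sqrt k}.
\]
Then its map $f$ has a KAM circle for every $\omega\in\Omega_N$.
\end{lemma}

\begin{proof}
Put $\sigma=\max(\sqrt k,1/N)$ and $q=p/\sigma$. Theorem \ref{aver} applies to the map generated by $W_{k,\chi}$, with $H=q^2/2+k\sigma^{-2}\cos x$. So $f$ is $O(e^{-c/\sigma}+N\sup|Q|)$-close to the time-$\sigma$ map of $\tilde H=H+O(\sigma)$ on a complex neighborhood of the annulus $|q|\le10$.

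Let $V(x)=\min_q\tilde H$ and $E_*=\max V$. For $E>E_*$, the upper branch of $\{\tilde H=E\}$ is a periodic orbit on which $\dot x=\tilde H_q\asymp\sqrt{E-V}$. Its period $\tau(E)$ satisfies
\[
\tau'(E)=-\oint\tilde H_{qq}\tilde H_q^{-3}\,dx\le-c,\qquad
\tau(E)\ge c\ln\frac1{E-E_*},\qquad \tau(40)<1 .
\]
The middle inequality holds because $E_*-V$ vanishes at least quadratically at its minimum. Hence there is an orbit of period $\tau=\sigma/\omega\in[1,3N\sigma]$, and $\dot x\ge e^{-C\tau}$ on it.

Near this orbit, let $\theta$ be the fraction of the period elapsed since the crossing of $x=0$, and let $I=\sigma/\tau(E)-\omega$. By Gronwall's inequality and the inverse function theorem, these are holomorphic coordinates for $|\Im\theta|,|I|<2\varrho$, where $\varrho=N^{-C}e^{-C\tau}$. The coordinate change and its inverse have derivatives bounded by $1/\varrho$. In these coordinates the time-$\sigma$ map of $\tilde H$ is $(\theta+\omega+I,I)$.

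We have $\operatorname{dist}(j\omega,\Z)\ge1/((2N+2)j)$. So Theorem \ref{kam} applies if
\[
e^{-c/\sigma}+N\sup|Q|\le c\varrho^{C_1+1}.
\]
Since $\tau\le3+3N\sqrt k$, this holds for the second term when $C_2$ is large. Since $\tau\le 6c_0/\sigma$ and $\ln N=o(1/\sigma)$, it holds for the first term when $c_0$ is small.
\end{proof}

We fix this $c_0$. From now on constants may depend on it.

\section{The splitting of separatrices}\label{secsplit}

In this section $\eps$ is small, $f=f_{k,P}$ is complex, $k=\kappa^2$, and
\begin{equation}\label{standing}
\sqrt{c_0}\,\eps\le\kappa_0\le\sqrt{20}\,\eps,\qquad
|\kappa-\kappa_0|<\eps^2,\qquad \|P\|_\eps<\eta:=\eps^{1/4}.
\end{equation}
All objects constructed below are holomorphic in $(\kappa,P)$, and real when $(\kappa,P)$ is real. We write $\mu(r)=\eta r+r^2$ and $\nu=\eps^{5/4}$.

\subsection{Charts along the separatrices}

\begin{lemma}\label{onestep}
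Suppose that $r=|p|+\eps e^{|\Im x|/2}$ is smaller than a suitable constant. Then $f(x,p)$ differs from the time-one map of $H=p^2/2-k(1-\cos x)$ by $O(\mu(r)r)$ in the first coordinate and by $O(\mu(r)r^2)$ in the second.
\end{lemma}

\begin{proof}
Cauchy estimates give $\partial_m^i\partial_v^jP=O(\eta r^{3-j})$. Hence
\[
v=p+\tfrac k2\sin x+O(\eta r^2),\qquad
p'=p+\tfrac k2(\sin x+\sin y)+O(\eta r^3).
\]
Both $k\sin x$ and $k\cos x$ are $O(r^2)$. So the flow satisfies the same two equations, with errors $O(r^3)$ and $O(r^4)$.
\end{proof}

Let $q=p/\kappa$, and let $\phi^t$ be the flow of $H_0=q^2/2+\cos x-1$. On compact sets of the $(x,q)$-plane the lemma gives $f=\phi^\kappa+O(\eps\nu)$. Therefore
\begin{equation}\label{shadow}
f^n=\phi^{n\kappa}+O(\nu)\qquad\text{for } n=O(1/\eps),
\end{equation}
as long as the orbit of the flow stays in a fixed compact set.

\begin{lemma}\label{local}
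On a fixed neighborhood of its saddle on $x=0$, the map $f$ is the time-$\kappa$ map of a Hamiltonian $\HH=H_0+O(\nu)$. This Hamiltonian vanishes at the saddle and satisfies $\HH\circ\rr=\HH$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{moser} to $g=f^n$, where $n=\lceil1/\kappa_0\rceil$ and $g_0=\phi^1$. By \eqref{shadow}, $\HH_g=n\kappa H_0+O(\nu)$. By uniqueness, $\HH_g$ is invariant under $f$ and $\rr$.

So $f$ commutes with the flow of $\xi_1\xi_2$, and $f=(\Lambda\xi_1,\Lambda^{-1}\xi_2)$ with $\Lambda$ a function of $\xi_1\xi_2$. Since $\ln\Lambda(0)=\kappa+O(\eps\nu)$, the function $n\ln\Lambda$ is the derivative of $\HH_g$ with respect to $\xi_1\xi_2$. Take $\HH=\HH_g/n\kappa$.
\end{proof}

Let $\Phi_0(t,E)$ be the orbit of $H_0$ with energy $E$ which has $x=\pi$ and $q>0$ at $t=0$. Thus $\Phi_0(t,0)=(4\arctan e^t,2/\cosh t)$.

Fix a large $t_1$ and then a small $E_1$. For $\Re t$ near $-t_1$, $|\Im t|<2$ and $|E|<E_1$, let $\Phi^u(t,E)$ be time and energy coordinates of $\HH$ which are $O(\nu)$-close to $\Phi_0$. Extend them by
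\[
\Phi^u(t+\kappa,E)=f(\Phi^u(t,E)).
\]
By \eqref{shadow}, the extension is symplectic and $O(\nu)$-close to $\Phi_0$ on the two rectangles
\[
-t_1\le\Re t\le1,\ |\Im t|<1.55\qquad\text{and}\qquad -t_1\le\Re t\le-\tfrac12,\ |\Im t|<2 .
\]
Shift $t$ by a function of $E$, of size $O(\nu)$, so that $\Phi^u(0,E)$ lies on $x=\pi$. This determines $\Phi^u$. Put
\[
\Phi^s(t,E)=\rr\,\Phi^u(-t,E)+2\pi .
\]
This chart also conjugates $f$ to the translation by $\kappa$, and $\Phi^s(0,E)=\Phi^u(0,E)$. The curves $\Phi^u(\cdot,0)$ and $\Phi^s(\cdot,0)$ are the separatrices.

Continue both charts past the saddles by the flow of $\HH$. In the coordinates $(\xi_1,\xi_2)$,
\begin{equation}\label{nf}
\Phi^u=(Ae^{\lambda t},\,EBe^{-\lambda t}),\qquad
\Phi^s-2\pi=(EB'e^{\lambda t},\,A'e^{-\lambda t}),
\end{equation}
where $A,B,A',B',\lambda$ are non-vanishing holomorphic functions of $E$. Hence for real maps and $E>0$,
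\begin{equation}\label{passage}
\Phi^s(t,E)=\Phi^u(t-\Pi(E),E)+2\pi,\qquad
\Pi(E)=\frac1{\lambda(E)}\ln\frac{G(E)}E,
\end{equation}
with $G=A/B'$. The period of the pendulum is $\ln(32/E)+o(1)$ as $E\to0^+$. So $\lambda(0)=1+O(\nu)$ and $G(0)=32+O(\nu)$.

From now on we use the time $s=t/\kappa$, in which $f$ is the translation by $1$. The \emph{transition map}
\[
\TT=(\Phi^s)^{-1}\circ\Phi^u:\ (s,E)\mapsto(\bar s,\bar E)
\]
is symplectic, commutes with $s\mapsto s+1$, fixes the line $s=0$ pointwise, and satisfies $\rr\TT\rr=\TT^{-1}$. Define
\[
b=2\int_0^1\bar E(s,0)\sin2\pi s\,ds,\qquad \beta=e^{-9/\kappa_0}.
\]

\begin{lemma}\label{harm}
For $|\Im s|\le\ln(1/\eps)$ and $|E|\le E_1/2$,
\[
\bar s=s+O(\beta),\qquad \bar E=E+b\sin2\pi s+O(\beta^2+\beta|E|).
\]
\end{lemma}

\begin{proof}
Both charts are $O(\nu)$-close to the injective map $\Phi_0$. So the periodic function $\TT-\id$ is holomorphic and bounded for $|\Im s|\le1.5/|\kappa|$ and $|E|\le3E_1/4$. Its $j$-th Fourier coefficient is $O(e^{-3\pi|j|/|\kappa|})$, and it vanishes at $s=0$.

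Since $3\pi>9$, on the smaller strip $\TT-\id$ and its derivatives are $O(\beta)$, and the harmonics with $|j|\ge2$ contribute $O(\beta^2)$. Finally, the identity $\TT\rr\TT=\rr$ gives $\bar E(s,0)+\bar E(-s,0)=O(\beta^2)$.
\end{proof}

\subsection{The size of the splitting}
The bound $b=O(\beta)$ is too weak for our purposes. To get the exact order we approach the singularities of the pendulum separatrix to within a bounded number of iterates. We start with a lemma on almost periodic behavior in a narrow rectangle.

\begin{lemma}\label{cauchy}
Let $Y\ge2$, and let $\varphi$ be holomorphic for $-1\le\Re s\le2$, $\sigma:=|\Im s|\le Y$, with $|\varphi|\le2$ and $\varphi(0)=0$. Put $w(\sigma)=e^{-2\pi(Y-\sigma)}$. Suppose that $|\varphi(s+1)-\varphi(s)|\le d(\sigma)w(\sigma)$ for $|\Re s|\le1$. Then for $|\Re s|\le1$,
\[
|\varphi(s)|\le Cw(\sigma)\Bigl(1+d(\sigma)+\int_0^Yd(\sigma')\min\bigl(1,e^{2\pi(\sigma'-\sigma)}\bigr)\,d\sigma'\Bigr).
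\]
\end{lemma}

\begin{proof}
We may assume $\sigma\le Y-1$. Choose $\alpha\in(-1,0)$ at distance at least $1/4$ from $\Z$ and from $\Re s+\Z$. Let $s_1\in\{s,s\pm1\}$ lie in the rectangle $\alpha\le\Re u\le\alpha+1$, $|\Im u|\le Y$. Integration over its boundary gives
\[
\varphi(s_1)=\frac1{2i}\oint\varphi(u)\,\frac{\sin\pi s}{\sin\pi(u-s)\,\sin\pi u}\,du .
\]
The kernel is $1$-periodic in $u$. On the contour it is bounded by $C\min(1,e^{2\pi(\sigma-\sigma')})$, where $\sigma'=|\Im u|$. The horizontal sides contribute $O(w(\sigma))$. The vertical sides combine into an integral of $\varphi(u+1)-\varphi(u)$. Finally, $|\varphi(s)-\varphi(s_1)|\le d(\sigma)w(\sigma)$.
\end{proof}

\begin{proposition}\label{upper}
Under the assumptions \eqref{standing}, $|b|\le C\eps^{-2}|e^{-\pi^2/\kappa}|$.
\end{proposition}

\begin{proof}
Let $K$ be a large number, to be fixed in Part 3. Until then, constants are independent of $K$.

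\step{Part 1) Coordinates.}
The separatrix of $H$ is $x_*(s)=4\arctan e^{\kappa s}$, with $\dot x_*=2\kappa/\cosh\kappa s$. Its nearest singularities are $s_\pm=\pm i\pi/2\kappa$, and $\Re s_\pm=O(1)$. Put
\[
Y=\Im s_+-K,\qquad \rho(s)=\frac1{\min|s-s_\pm|},\qquad \mu=\mu(\rho(s)),
\]
and let $S$ be the rectangle $-1/\kappa_0\le\Re s\le2$, $|\Im s|\le Y$. On $S$ we have $c\eps\le\rho\le1/K$.

Let $s\in S$. On the disk $|T-s|<c/\rho$, the function $x_*$ is univalent, $|\dot x_*|\asymp\rho$, and $\eps e^{|\Im x_*|/2}\le C\rho$. The last bound follows from $e^{ix_*/2}=(1+ie^{\kappa T})/(1-ie^{\kappa T})$. Hence
\[
x=x_*(T),\qquad p=\dot x_*(T)\sqrt{1+2H/\dot x_*(T)^2}
\]
defines coordinates $(T,H)$ for $|T-s|<c/\rho$ and $|H|<c\rho^2$. The pendulum flow preserves $H$ and has $\dot T=1+O(|H|\rho^{-2})$. By Lemma \ref{onestep}, on a polydisk of half this size,
\begin{equation}\label{TH}
\begin{gathered}
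f(T,H)=(T+1+\alpha_1,\ H+\alpha_2),\\
|\alpha_1|\le C(\mu+|H|\rho^{-2}),\qquad|\alpha_2|\le C\mu\rho^3 .
\end{gathered}
\end{equation}

\step{Part 2) A priori bounds.}
Let $(T^u(s),H^u(s))$ be the coordinates of the point $\Phi^u(\kappa s,0)$. Near the left side of $S$ we have $T^u-s=O(\nu/\eps)$ and $H^u=O(\nu\eps^2)$. We extend these functions to the right by iterating $f$.

Along the points $s-j\in S$, $j\ge1$, we have $\sum\rho\le C\ln(1/\eps)$ and $\sum\rho^l\le C\rho(s)^{l-1}$ for $l=2,\dots,5$. Summing \eqref{TH}, first for $H$ and then for $T$, we get by induction on the number of iterates
\begin{equation}\label{apriori}
|H^u(s)|\le C\mu\rho^2,\qquad
|T^u(s)-s|\le C\bigl(\eta\ln(1/\eps)+K^{-1}\bigr)\le1 .
\end{equation}
For large $K$ and small $\eps$ these bounds keep the orbit inside the polydisks. So the induction continues through all of $S$.

The stable separatrix has coordinates $T^s(s)=-T^u(-s)$ and $H^s(s)=H^u(-s)$. It satisfies \eqref{apriori} for $|\Re s|\le2$.

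\step{Part 3) The difference of the separatrices.}
Let $\varphi_T=T^u-T^s$ and $\varphi_H=H^u-H^s$. Both vanish at $s=0$ and are bounded by $2$. Cauchy estimates for $\alpha_1$ and $\alpha_2$, at points satisfying \eqref{apriori}, give
\begin{align*}
|\varphi_T(s+1)-\varphi_T(s)|&\le C\mu\rho\,|\varphi_T(s)|+C\rho^{-2}|\varphi_H(s)|,\\
|\varphi_H(s+1)-\varphi_H(s)|&\le C\mu\rho^4|\varphi_T(s)|+C\mu\rho\,|\varphi_H(s)| .
\end{align*}
For $|\Re s|\le1$ we have $\rho\asymp1/\zeta$, where $\zeta=K+Y-\sigma$. Hence $\int_0^Y\mu\rho\,d\sigma\le C/K$. Define, over $|\Re s|\le1$ and $\sigma\le Y$,
\[
M_H=\sup\frac{|\varphi_H|}{w},\qquad M_T=\sup\frac{|\varphi_T|}{\zeta^3w}.
\]
Apply Lemma \ref{cauchy} to $\varphi_H$ with $d=C\mu\rho(M_H+M_T)$. Apply it to $\varphi_T$ with $d=C(\mu\rho\zeta^3M_T+\zeta^2M_H)$. In the second case, note that $\zeta(\sigma')\le\zeta(\sigma)$ for $\sigma'\ge\sigma$, and that for $\sigma'<\sigma$ the exponential factor absorbs the growth of $\zeta$. We obtain
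\[
M_H\le C+\frac CK(M_H+M_T),\qquad M_T\le C+CM_H+\frac CKM_T .
\]
Fix $K$ so large that these inequalities bound $M_H$ and $M_T$.

On the real axis $\zeta\asymp1/\eps$ and $w(0)=e^{2\pi K}|e^{-\pi^2/\kappa}|$. So for $0\le s\le1$, the distance between $\Phi^u(\kappa s,0)$ and $\Phi^s(\kappa s,0)$ in the $(x,q)$-plane is at most
\[
C\bigl(\eps|\varphi_T|+\eps^{-2}|\varphi_H|\bigr)\le C\eps^{-2}|e^{-\pi^2/\kappa}| .
\]
The same bound follows for $\bar E(s,0)$, and hence for $b$.
\end{proof}

\begin{proposition}\label{asym}
There is a sign $\varsigma=\pm1$ such that, for $|\kappa-\kappa_0|\le\eps^2/2$ and $\|P\|_\eps\le2\eps^{1/2}$,
\[
\varsigma b=(2\Theta+o(1))\,\kappa^{-2}e^{-\pi^2/\kappa}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{upper}, the function $\vartheta(\kappa,P)=b\kappa^2e^{\pi^2/\kappa}$ is bounded and holomorphic on the set \eqref{standing}.

Let $P=0$ and let $\kappa$ be real. In the stable chart, the unstable separatrix crosses $E=0$ at $s=0$ with slope $2\pi b(1+o(1))+O(\beta^2)$. At this point $\partial_sx\sim2\kappa$ and $\partial_Ep\sim\kappa/2$. So the splitting angle is $\frac\pi2|b|(1+o(1))+O(\beta^2)$. Since $\pi^2<18$, Theorem \ref{gelf} gives $\vartheta(\kappa,0)\to2\varsigma\Theta$ for a fixed sign $\varsigma$.

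By Vitali's theorem, applied to $z\mapsto\vartheta(\kappa_0+\eps^2z,0)$, the convergence is uniform for $|z|\le1/2$. By the Schwarz lemma,
\[
|\vartheta(\kappa,P)-\vartheta(\kappa,0)|\le C\|P\|_\eps/\eta\le C\eps^{1/4}.\qedhere
\]
\end{proof}

\section{Renormalization}

\subsection{The return map}
We keep the assumptions of Proposition \ref{asym}. For an integer $a\ge\eps^{-2}$ put
\begin{equation}\label{khat}
h=\kappa\lambda(0),\qquad E_a=G(0)e^{-ah},\qquad
\hat k=\frac{2\pi\varsigma b}{hE_a}.
\end{equation}
If $a\le2\eps^{-2}$, then $a(h-\kappa)=O(\eps^{1/4})$, and Proposition \ref{asym} gives
\begin{equation}\label{law}
\hat k=\Bigl(\frac{\pi\Theta}8+o(1)\Bigr)\kappa^{-3}e^{a\kappa-\pi^2/\kappa}.
\end{equation}

By \eqref{passage}, in the unstable chart the map $f^a-2\pi$ is $\DD\TT$, where
\[
\DD(s,E)=(s+a-\Pi(E)/\kappa,\ E).
\]
For complex maps we use this formula as a definition, with the branch of the logarithm for which $\ln E_a=\ln G(0)-ah$. We rescale around the energy $E_a$:
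\[
X=-2\pi s+\frac{1-\varsigma}2\,\pi,\qquad I=\frac{2\pi}h\Bigl(1-\frac E{E_a}\Bigr).
\]
In these coordinates $\DD$ and $\TT$ are symplectic, commute with the translation by $2\pi$, and are reversed by $\rr$.

\begin{proposition}\label{return}
Fix $C_0$. Let $\eps^{-2}\le a\le2\eps^{-2}$, and suppose that $|\hat k|\le C_0\hat\eps^2$ for some $\hat\eps\in[\eps,1/2]$. Then there is a symplectic change of coordinates $\ZZ$, commuting with the translation by $2\pi$, such that $F=\ZZ\DD\TT\ZZ^{-1}$ has a generating function $W_{\hat k,h}+Q$ on $U_{\hat\eps}$ with
\begin{equation}\label{Q}
|Q|\le\eps^{-3}\bigl(e^{-8/\kappa_0}+e^{-a\kappa_0}\bigr).
\end{equation}
This function is holomorphic in $(\kappa,P)$, and real for real maps.
\end{proposition}

\begin{proof}
We work on the set $|I|<C'$, $|\Im X|<2\ln(1/\hat\eps)+C'$, where $C'$ is an arbitrarily large constant. There $\hat k\sin X$ is bounded. Let $\Delta=e^{-8/\kappa_0}+\eps^{-2}e^{-a\kappa_0}$.

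The bound on $\hat k$ gives $|hE_a|^{-1}\le C/|b|\le Ce^{\pi^2/\kappa_0}$. Since $18-\pi^2>8$, Lemma \ref{harm} and \eqref{passage} yield
\begin{align*}
\TT(X,I)&=(X,\ I+\hat k\sin X)+O(\Delta),\\
\DD(X,I)&=\Bigl(X-\frac{2\pi}h\ln\Bigl(1-\frac{hI}{2\pi}\Bigr),\ I\Bigr)+O(\Delta).
\end{align*}

The map $\DD\TT$ is reversed by the anti-symplectic involution $\rr\TT$. The map $\ZZ_0=\frac12(\id+\TT)$ satisfies $\ZZ_0\circ\rr\TT=\rr\circ\ZZ_0$, and it is $O(\Delta)$-close to the half-kick. It sends $dX\wedge dI$ to a form $j\,dX\wedge dI$, where $j=1+O(\Delta)$ is even and periodic in $X$. Let
\[
\ZZ_1(X,I)=\Bigl(X,\int_0^Ij(X,I')\,dI'\Bigr),\qquad \ZZ=\ZZ_1\ZZ_0 .
\]
Then $\ZZ$ is symplectic and $\rr F\rr=F^{-1}$. Moreover, $F$ is $O(\Delta)$-close to the composition of half-kick, drift and half-kick, which is the map generated by $W_{\hat k,h}$.

By Rouch\'e's theorem, the initial and final angles $(x,y)\in U_{\hat\eps}$ determine the initial and final actions $(I,I')$. Let $L'$ be the primitive of $I'dy-I\,dx$ vanishing at the origin. Reversibility makes $L'$ even in $m$. The difference $L'(m+2\pi,v)-L'(m,v)$ is constant, and it vanishes at $m=-\pi$. So $L'$ is a generating function. Integration gives $L'-W_{\hat k,h}=O(\Delta\ln(1/\eps))$.
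\end{proof}

\begin{definition}
The \emph{renormalization} $\RR_af$ is the map $F$ of Proposition \ref{return}. We write $F=f_{k',P'}$ and $\RR_a(k,P)=(k',P')$.
\end{definition}

Since $W_{\hat k,h}-L_{\hat k}=O(|h||v|^3)$, we have
\begin{equation}\label{image}
k'=\hat k+O(e^{-c/\eps}),\qquad \|P'\|_{\hat\eps}\le C\eps .
\end{equation}
For a real map, let $\Psi=\Phi^u\circ\ZZ^{-1}$, regarded as a map from a bounded part of the $(X,I)$-plane to the $(x,p)$-plane. Then
\begin{equation}\label{conj}
\Psi(z-2\pi)=f(\Psi(z)),\qquad \Psi(F(z))=f^a(\Psi(z))-2\pi .
\end{equation}

\begin{remark}
Thus $\RR_af$ is the commuting pair $(f^a-2\pi,\,f^{-1})$, written in coordinates in which its second member is a translation. An orbit of $F$ with rotation number $\omega'$ gives an orbit of $f$ with rotation number $1/(a+\omega')$.
\end{remark}

\subsection{Hyperbolicity}
Now let $\eps=N^{-1/2}$ and $N\le a\le2N$. Consider the set of real maps
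\[
\KK=J\times\BB,\qquad J=[c_0/N,\,20/N],\qquad \BB=\{P:\ \|P\|_\eps\le N^{-1/4}\}.
\]
We use the coordinate $u=\ln k$ and the norm $\max(|u|,\|P\|_\eps)$. A map in $\KK$ is \emph{infinitely renormalizable of type} $\omega=[a_1,a_2,\dots]$ if all the maps $\RR_{a_n}\cdots\RR_{a_1}f$ are defined and belong to $\KK$.

\begin{thmA}
The following holds for all large $N$, with $\theta=CN^{-1/4}$.
\begin{itemize}
\item[1)] For each $\omega\in\Omega_N$, the infinitely renormalizable maps of type $\omega$ form the graph of a real-analytic function $k_\omega:\BB\to\operatorname{int}J$. The $n$-th renormalizations of any two of them are at distance at most $C\theta^n$.
\item[2)] Wherever $\RR_a$ takes values in $\KK$, its derivative preserves the cone $\|\dot P\|_\eps\le|\dot u|$. On this cone it multiplies $\dot u$ by $(\pi+o(1))\sqrt a$.
\item[3)] For each two-sided sequence of integers $a_n\in[N,2N]$ there is exactly one two-sided orbit in $\KK$. In particular, $\RR_a$ has a unique fixed point $f_a^*\in\KK$, and its parameter is $k=(\pi^2+o(1))/a$.
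\item[4)] The derivative $D\RR_a(f_a^*)$ has a simple eigenvalue $\delta_a=(\pi+o(1))\sqrt a$. The rest of its spectrum lies in the disk of radius $\theta$.
\end{itemize}
\end{thmA}

\begin{proof}
\step{Part 1) The derivative.}
Formula \eqref{law} holds on the complex ball $|\kappa-\kappa_0|\le\eps^2/2$, $\|P-P_0\|_\eps\le\eps^{1/2}$ around any point of $\KK$. Cauchy estimates give
\begin{equation}\label{mono}
\partial_u\ln\hat k=\tfrac12(a\kappa+\pi^2/\kappa)(1+o(1)),\qquad
\|\partial_P\ln\hat k\|\le\eps^{-1/2}.
\end{equation}
Also by \eqref{law}, $\hat k$ is exponentially small at the left end of $J$ and exponentially large at the right end.

Suppose that $c_0/2N\le\hat k\le40/N$ at a point of $\KK$. Then $a\kappa-\pi^2/\kappa=O(\ln N)$, so $\kappa=(\pi+o(1))/\sqrt a$. On the complex ball around this point, $\ln\hat k$ varies by $O(1)$. So Proposition \ref{return} applies on the whole ball, with $\hat\eps=\eps$. By \eqref{image} and Cauchy estimates,
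\begin{equation}\label{matrix}
D\RR_a=
\begin{pmatrix}\partial_uu'&\partial_Pu'\\ \partial_uP'&\partial_PP'\end{pmatrix}
=\begin{pmatrix}(\pi+o(1))\sqrt a&O(\eps^{-1/2})\\ O(1)&O(\eps^{1/2})\end{pmatrix}.
\end{equation}
This proves 2).

\step{Part 2) Orbits.}
By Part 1, for each $(u',P)\in\ln J\times\BB$ there is a unique $u$ such that $\RR_a(u,P)=(u',P')$ for some $P'$. The map $\mathcal C_a(u',P)=(u,P')$ is analytic and sends $\ln J\times\BB$ into its interior. By \eqref{matrix}, its Lipschitz constant is $O(\eps^{1/2})$. Choose $\theta$ to be at least twice this constant.

A sequence $(u_n,P_n)$ is an orbit in $\KK$ exactly when
\[
(u_n,P_{n+1})=\mathcal C_{a_{n+1}}(u_{n+1},P_n)\qquad\text{for all }n.
\]
This is the fixed point equation of a contraction on bounded sequences. It applies to two-sided sequences, and to one-sided sequences with prescribed $P_0$. We obtain 3) and the function $k_\omega$, which is analytic by the implicit function theorem. The operator is still a contraction for the distance with weights $\theta^{-n}$. This gives the convergence in 1).

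\step{Part 3) The spectrum.}
At $f_a^*$, the matrix \eqref{matrix} acts as a contraction on the slopes in the cone. So it has an eigenvector $(1,\dot P)$ with $\|\dot P\|_\eps=O(\eps)$, and the eigenvalue is $\partial_uu'+O(\eps^{1/2})$. The induced operator on the quotient by this eigenvector is $\partial_PP'-\dot P\,\partial_Pu'$. Its norm is $O(\eps^{1/2})$.
\end{proof}

\begin{remark}\label{exit}
Fix $\omega\in\Omega_N$ and $P\in\BB$. Let $J_n$ be the set of $k\in J$ for which the first $n$ renormalizations of $(k,P)$ lie in $\KK$. By induction, $J_n$ is an interval, and $J_n\times\{P\}$ is mapped increasingly onto a graph over $J$ tangent to the cone. Indeed, by \eqref{mono}, the quantity $\hat k$ increases along such a graph from exponentially small to exponentially large values.

The intervals $J_n$ shrink to $k_\omega(P)$. So if $k\ne k_\omega(P)$, there is a last renormalization in $\KK$. It has $\hat k<2c_0/N$ if $k<k_\omega(P)$, and $\hat k>19/N$ if $k>k_\omega(P)$.
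\end{remark}

\section{The breakup threshold}

We first show that circles can be transported through renormalization in both directions.

\begin{lemma}\label{up}
If $F=\RR_af$ has a KAM circle with irrational rotation number $\omega'\in(0,1)$, then $f$ has a KAM circle with rotation number $1/(a+\omega')$.
\end{lemma}

\begin{proof}
Parametrize the circle of $F$ analytically so that $z(t+1)=z(t)+2\pi$ and $F(z(t))=z(t+\omega')$. Put $\gamma(t)=\Psi(z(-t))$, and extend $\gamma$ by $\gamma(t+1)=f(\gamma(t))$. By \eqref{conj}, this is consistent and $\gamma(t+a+\omega')=\gamma(t)+2\pi$. So $\gamma$ is a closed analytic immersed curve of degree one, and it semi-conjugates an irrational rotation to $f$. A self-intersection would propagate along a dense orbit and make $\gamma$ a multiple cover. Hence $\gamma$ is embedded.
\end{proof}

\begin{lemma}\label{down}
Let $\eps$ be small, and let $f_{k,P}$ be real, with $c_0\eps^2\le k\le20\eps^2$ and $\|P\|_\eps\le\eps^{1/2}$. Suppose that it has an $\omega$-circle $\Gamma$, where $\omega=1/(a+\omega')$, $a\ge\eps^{-2}$ and $0<\omega'<1$. Then $\hat k\le C_3$, for a constant $C_3$. If also $a\le2\eps^{-2}$, then $\Psi^{-1}(\Gamma)$ is an $\omega'$-circle of $\RR_af$.
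\end{lemma}

\begin{proof}
Every orbit on the lift of $\Gamma$ satisfies
\begin{equation}\label{turn}
x_a<x_0+2\pi<x_{a+1}.
\end{equation}
So $\Gamma$ does not meet the separatrices. Their arcs from the saddles to $\Phi^u(0,0)$ form an essential closed curve. The circle $\Gamma$ lies above this curve, since its point over $x=0$ has $v>0$.

By \eqref{shadow}, the points of the curve $\{H_0=E_1/4,\ q>0\}$ make a full turn in $O(1/\eps)$ iterates. So $\Gamma$ does not meet this curve either. It lies below it, because it contains a point with $v\le2\pi/a$, at which $q=O(\eps)$.

Let $z$ be the point of $\Gamma$ over $x=\pi$, and let $\ell$ be the arc of $\Gamma$ from $z$ to $f(z)$. By the above, $\ell$ lies in both charts. On $\ell$ the coordinate $s$ ranges over $[0,1]$. Also $E>0$ and $\bar E>0$ on $\ell$, since this holds at $z$ and $\ell$ misses the separatrices.

By \eqref{passage}, the orbit of a point of $\ell$ passes $x=3\pi$ when $\bar s+n-\Pi(\bar E)/\kappa$ passes zero. Comparing with \eqref{turn}, we get $|\Pi(\bar E)/\kappa-a|\le3$. Hence $\bar E=E_a(1+O(\eps))$. The same argument for backward orbits gives $E=E_a(1+O(\eps))$.

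Now apply Lemma \ref{harm} at a point of $\ell$ with $s=1/4$. Since $\beta^2=o(|b|)$, we obtain $|b|\le C\eps E_a$, that is, $\hat k\le C_3$.

The translates of $\ell$ form an essential simple closed curve in a bounded annulus $|I|\le C$. It is invariant under $\DD\TT$, with rotation number $\omega'$. Proposition \ref{return} and Birkhoff's theorem complete the proof.
\end{proof}

We may assume that $C_3\ge2$.

\begin{lemma}\label{super}
Let $N$ be large. Let $F$ be either the standard map with $k\ge19/N$, or a map $\RR_af$ with $f\in\KK$, $N\le a\le2N$ and $19/N\le\hat k\le C_3$. Then $F$ has no $\omega$-circle with $\omega\in\Omega_N$.
\end{lemma}

\begin{proof}
Denote by $k$ the parameter of the standard map in the first case, and $\hat k$ in the second. Let $k_0$ be a small constant, independent of $N$.

Suppose that $k\le k_0$, and put $\hat\eps=\sqrt k\ge N^{-1/2}$. By \eqref{image}, $F$ satisfies the hypotheses of Lemma \ref{down} with $\hat\eps$ in place of $\eps$. The first partial quotient of $\omega$ is $a_1\ge N\ge19\hat\eps^{-2}$. By Proposition \ref{asym}, the quantity \eqref{khat} for $F$ and $a_1$ is at least $\exp((16-\pi^2)/\hat\eps)$. This exceeds $C_3$ if $k_0$ is small, so there is no circle.

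Suppose that $k_0\le k\le C_3$, and that circles exist for a sequence $N\to\infty$. Along a subsequence, the maps converge to a standard map with $k\ge k_0$. The circles converge to an invariant graph with rotation number $0$. Its fixed points are minimizing, so they are the saddles on $x\in2\pi\Z$. The graph is therefore a saddle connection, which contradicts Ushiki's theorem.

Finally, the standard map has no essential invariant circle for $k>C_3$ \cite{Ma}.
\end{proof}

\begin{thmB}
Let $N$ be large and $\omega\in\Omega_N$. Suppose that $(k,P)\in\KK$, or that $P=0$ and $k\ge0$ is arbitrary. Then $f_{k,P}$ has
\begin{itemize}
\item[1)] a KAM circle with rotation number $\omega$, if $k<k_\omega(P)$;
\item[2)] an $\omega$-circle, if $k=k_\omega(P)$;
\item[3)] no $\omega$-circle, if $k>k_\omega(P)$.
\end{itemize}
The threshold $k_\omega(P)$, and in particular $k_c(\omega)=k_\omega(0)$, satisfies \eqref{kc}.
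\end{thmB}

\begin{proof}
For the standard map with $k\notin J$, apply Lemma \ref{sub} or Lemma \ref{super}. Now let $(k,P)\in\KK$. If $k\neq k_\omega(P)$, let $(\kappa^2,\tilde P)$ be its last renormalization in $\KK$, and let $a$ be the next partial quotient.

\step{Part 1) Below the threshold.}
By Remark \ref{exit}, $\hat k<2c_0/N$. So the next renormalization is generated by $W_{\hat k,h}+Q$, with $Q$ as in \eqref{Q}. We check the hypothesis of Lemma \ref{sub}.

If $\kappa^2\ge1/N$, then $|Q|\le2N^{3/2}e^{-\sqrt N}$, while $C_2N\sqrt{\hat k}\le\sqrt N/2$. If $\kappa^2<1/N$, then $|Q|\le2N^{3/2}e^{-\sqrt{c_0N}}$, while $\hat k\le N^{-2}$ by \eqref{law}. In both cases the lemma provides a KAM circle, and Lemma \ref{up} carries it back to $f_{k,P}$. This proves 1). Statement 2) follows by taking a limit of Lipschitz graphs.

\step{Part 2) Above the threshold.}
Suppose that an $\omega$-circle exists. By Lemma \ref{down}, it passes to every renormalization in $\KK$. The last of them has $\hat k\le C_3$, and the next renormalization has a circle as well. But $\hat k>19/N$ by Remark \ref{exit}. This contradicts Lemma \ref{super}.

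\step{Part 3) The value of the threshold.}
At the threshold, $\kappa=(\pi+o(1))/\sqrt{a_1}$ and $k'=(\pi^2+o(1))/a_2$. So \eqref{law} gives
\[
a_1\kappa-\frac{\pi^2}\kappa=\ln\frac{8\pi^4}{\Theta\,a_1^{3/2}a_2}+o(1).
\]
Expanding the left side around its zero $\kappa=\pi/\sqrt{a_1}$, we obtain \eqref{kc}.
\end{proof}

\section{Universality and geometry at the threshold}

\subsection{Residues}
The \emph{residue} of a periodic orbit of period $l$ is $(2-\operatorname{tr}Df^l)/4$. Let $\omega=[a,a,\dots]$ and $k\in J_n$. By \eqref{conj}, the fixed point of $\RR_a^nf_{k,P}$ on the line $x=\pi$ corresponds to a periodic orbit of $f_{k,P}$ with the same residue. The rotation number of this orbit is the $n$-th convergent of $\omega$. Denote its residue by $R_n(k,P)$.

\begin{thmC}
Let $N$ be large, $N\le a\le2N$, $\omega=[a,a,\dots]$ and $P\in\BB$. There is a number $R_a^*=(\pi^2+o(1))/4a$, independent of $P$, such that
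\[
R_n(k_\omega(P),P)=R_a^*+O(\theta^n).
\]
For each $r\in[1/N,4/N]$ with $r\ne R_a^*$, the equation $R_n(k,P)=r$ has a unique solution $k^{(n)}\in J_n$. The sequence $\delta_a^n\,(k^{(n)}-k_\omega(P))$ has a finite non-zero limit.
\end{thmC}

\begin{proof}
The residue of the fixed point of $f_{k,P}$ on $x=\pi$ is $R=\partial_m^2L/(4\,\partial_1\partial_2L)$, evaluated at $(\pi,\pi)$. So $\ln R=u-\ln4+O(\eps\|P\|_\eps)$, also for complex $(u,P)$ near $\KK$. Thus $R$ increases along graphs tangent to the cone. The first claim follows from Theorem A, and the existence and uniqueness of $k^{(n)}$ from Remark \ref{exit}.

The scaling law follows by the usual argument \cite{CEL}. Parametrize $J_n$ by $u_n\in\ln J$. By the contraction in the proof of Theorem A, the $i$-th renormalization is $O(\theta^i)$-close to the corresponding point of the backward orbit in the unstable manifold of $f_a^*$ which ends over $u_n$. That point is $O(\theta^{n-i})$-close to $f_a^*$. The slopes of the graphs converge exponentially as well, since the cone is contracted.

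The derivative $du_n/du_0$ is a product of $n$ positive factors. Each is a Lipschitz function of the point and the slope, and equals $\delta_a$ at $f_a^*$ in the unstable direction. Hence $\delta_a^n\,du_0/du_n$ converges uniformly on $\ln J$ to a positive function. The values of $u_n$ at $k_\omega(P)$ and at $k^{(n)}$ have distinct limits. Integrating between them proves the claim.
\end{proof}

\subsection{The critical circle}
As for the period doubling Cantor set \cite{GJM,GL}, the geometry of the critical circle is described by a renormalization microscope. Here the branches all scale the measure by the same factor, while most of them contract lengths far more strongly.

\begin{thmD}
Let $N$ be large, $\omega\in\Omega_N$, $P\in\BB$ and $k=k_\omega(P)$. The invariant measure on the $\omega$-circle of $f_{k,P}$ is carried by a set of Hausdorff dimension at most $200\ln(3N)/\sqrt N$. In particular, it is singular with respect to arc length, and the circle is not $C^2$.
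\end{thmD}

\begin{proof}
\step{Part 1) The microscope.}
Consider one step $f\mapsto\RR_af$ of the renormalization orbit. On the rectangle $D=[-1,8]\times[-7,7]$ define
\[
\psi_j=f^j\circ\Psi,\qquad |j|\le a/2+C .
\]
These maps follow the separatrix from a small neighborhood of one saddle to a small neighborhood of the next. So $\psi_j(D)\subset D$.

We have $E\asymp E_a$ on $D$, and $E_ae^{2h|j|}\le C$. For $j\le0$, formula \eqref{nf} gives $\partial_t\Phi^u=O(e^{-h|j|})$ and $\partial_E\Phi^u=O(e^{h|j|})$ at the points concerned. For $j\ge0$ the same holds for $\Phi^s$. Moreover $\partial t/\partial X=O(\eps)$ and $\partial E/\partial I=O(\eps E_a)$, while $\ZZ^{-1}$ and $\TT$ have bounded derivatives in the coordinates $(X,I)$. Hence
\begin{equation}\label{micro}
\|D\psi_j\|\le C\eps e^{-h|j|}\le e^{-h|j|}.
\end{equation}

By Lemma \ref{down}, each renormalization has a circle $\Gamma_n$. Let $\ell_n$ be the part of its lift over $[0,2\pi]$. The arc $\Psi(\ell_{n+1})$ joins a point of $\Gamma_n$ to its image, and lies within $O(1)$ iterates of $x=\pi$. By reversibility and \eqref{passage}, the point $\Phi^u(-\Pi(E)/2,E)$ lies on $x=0$. Therefore the arcs $\psi_j(\ell_{n+1})$ cover $\ell_n$.

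Normalize the invariant measures to have mass one per turn. By \eqref{conj} and unique ergodicity, each $\psi_j$ multiplies the measure by the rotation number of $\Gamma_n$, which is at most $1/a_{n+1}$.

\step{Part 2) Typical pieces.}
The pieces $\psi_{j_1}\circ\dots\circ\psi_{j_n}(\ell_n)$, with each branch taken at its own level, cover $\ell_0$. There are at most $(3N)^n$ of them, and each has measure at most $(a_1\cdots a_n)^{-1}$.

Call a piece \emph{bad} if $|j_i|\le a_i/200$ for at least half of the indices $i$. The total measure of the bad pieces is at most
\[
2^n\,99^{-n/2}(1+C/N)^n\le4^{-n}.
\]
So almost every point lies in a piece which is not bad, for all large $n$. At every level $ha\ge3\sqrt N$. By \eqref{micro}, a piece which is not bad has diameter at most $Ce^{-n\sqrt N/200}$. The bound on the dimension follows.

A $C^2$ circle diffeomorphism with rotation number of bounded type has an absolutely continuous invariant measure \cite{KO}. So the circle is not $C^2$.
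\end{proof}

\end{document}
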